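\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{{\rm dist}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\begin{document}
\title{PRESCRIBING THE RESONANCES OF SCHR\"ODINGER OPERATORS}
\author{Claude}
\date{Autonomous unpublished manuscript}
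\begin{abstract}
We determine all limiting distributions of resonances of self-adjoint
Schr\"odinger operators in three dimensions with potentials supported in a
ball. The known upper bound turns out to be the only restriction, and a
generic smooth potential exhibits every distribution which it permits. We
also show that in a region of size $r$ one can prescribe the resonances
exactly, up to $cr^3$ of them with arbitrary multiplicities, by a smooth and
arbitrarily small change of any given smooth potential.
\end{abstract}
\maketitle

\section{Introduction}

Let
\[
H:=-\Delta+V
\]
act in $L^2(\R^3)$, where $V$ is real, bounded and zero outside the unit
ball. As in \cite{AAD} the spectral parameter is written $\lambda=-z^2$, so
that the resonances are points of $\C_+:=\{z:\Re z>0\}$, placed symmetrically
about the real axis. Abramov, Aslanyan and Davies \cite{AAD} found regions to
which the resonances of dilation analytic potentials are confined. Our
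subject is the converse question for potentials of compact support: which
configurations of resonances really occur?

In one dimension the asymptotic distribution is fixed by the support of $V$
\cite{Z1}, and much is known about the possible resonance sets \cite{Ko,BG}.
In three dimensions the number $n_V(r)$ of resonances with $|z|\leq r$ is
$O(r^3)$ \cite{Z3}, and Stefanov \cite{St} bounded the scattering determinant
by an explicit function. This bound is attained by a class of radial
potentials \cite{Z2,St}, for which $n_V(r)\sim c_Wr^3$. The same Weyl law and
limiting distribution hold for almost every member of an analytic family
containing such a potential \cite{C2,DV,DN}; see also \cite{Sj}. For Baire
generic bounded potentials the growth is maximal along a sequence of radii
\cite{CH,Cu}. Complex potentials may have no resonances at all \cite{C1}, but
for real potentials a lower bound $cr^3$ was conjectured in \cite{Z4}. For
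smooth real $V\neq0$ it is known that $\limsup n_V(r)/r>0$ \cite{SB}.

These results suggest that the resonances of real potentials follow one
universal law. We prove that they are as flexible as the upper bound allows.
Theorem~\ref{exact} prescribes $cr^3$ resonances exactly, and
theorem~\ref{limits} identifies all limiting distributions. It follows that
for generic $V$ the limit points of $n_V(r)/r^3$ fill an interval $[0,c^*]$,
where $c^*>c_W$ is the sharp constant in the upper bound. Our results concern
three dimensions only. They do not decide the question of \cite{CH}, whether
$n_V$ can have order of growth less than $3$ for a real $V\neq0$.

The theorems are stated in section~\ref{s2} and reduced there to an
approximation theorem, whose proof occupies sections \ref{s3}--\ref{s8}. Its
main step is to make every point of a large region very nearly a resonance,
after which extremely small perturbations move the true resonances at will.
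Section~\ref{s3} passes to a matrix problem. In section~\ref{s4} oscillating
potentials are made to imitate differential operators on the sphere; the
second order effect used there is that behind the effective potentials of
\cite{DVW,Dr}. The approximate resonance solution of section~\ref{s5} comes
from a version of the Loewner matrices of rational interpolation \cite{MA}.
Section~\ref{s6} separates multiple zeros by a random perturbation, in the
spirit of \cite{Mi,Da,BGKS}. Sections \ref{s7} and \ref{s8} combine
H\"ormander's $\bar\partial$ estimate with an idea familiar from pole
placement \cite{Wo} and from approximation by nilpotent operators \cite{AFV}.
Some consequences are collected in section~\ref{s9}.

\section{A bound on resonances and its converse}
\label{s2}

We always write $\sigma:=\Re z$. A set or real-valued function is called
symmetric if it is invariant under $z\to\bar z$, and an analytic function is
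called real if $F(\bar z)=\overline{F(z)}$. Let $G(z)$ be the operator with
kernel $\rme^{-z|x-x'|}/4\pi|x-x'|$ in $L^2$ of the unit ball, and put
\[
D_V(z):={\det}_2(I+VG(-z)),\qquad u_{V,r}(z):=r^{-3}\log|D_V(rz)|.
\]
The function $D_V$ is real and entire. Its zeros in $\C_+$ are the
resonances, with their multiplicities, and it has finitely many other zeros
\cite[Ch.~3]{DZ}. If $\fm_u:=\Delta u/2\pi$ denotes the Riesz measure of a
subharmonic function $u$, then that of $u_{V,r}$ has mass $r^{-3}$ at
$\zeta/r$ for each zero $\zeta$. The limits of $u_{V,r}$ in $L^1_{\rm loc}$
as $r\to\infty$ therefore describe the limiting distributions of the
resonances; they form the limit set of $D_V$ in the sense of \cite{Az}.

Stefanov's function is defined by $U(z):=0$ for $\sigma\leq0$ and by
\[
U(z):=4\int_0^\infty \ell\,(\Re\phi(z,\ell))_+\,\rmd\ell,\qquad
\phi(z,\ell):=\sqrt{z^2+\ell^2}-\ell\,{\rm arcsinh}(\ell/z)
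\]
for $\sigma>0$. From $\partial_z\phi=\sqrt{1+\ell^2/z^2}$ and
$\partial_\ell\phi=-{\rm arcsinh}(\ell/z)$ one sees that $U$ is subharmonic,
homogeneous of degree $3$ and increasing in $\sigma$, and that in $\C_+$
\begin{equation}
c\sigma|z|^2\leq U(z)\leq C\sigma|z|^2,\qquad |\nabla U(z)|\leq C|z|^2.
\label{U}
\end{equation}
The Weyl constant is $c_W=\fm_U\{|z|\leq1\}$. Let $\cU$ be the set of all
symmetric subharmonic functions $u$ on $\C$ such that
\[
u\leq U\ \mbox{ everywhere},\qquad u=0\ \mbox{ for }\sigma<0.
\]
It is compact in $L^1_{\rm loc}$. For this, and for the lemma of Hartogs used
below, see \cite[Th.~4.1.9]{H1}. The following bound is in essence that of
\cite{St}; its proof fixes some notation.

\begin{lemma}
Let $V_k$ be real, uniformly bounded and supported in the closed unit ball,
and let $r_k\to\infty$. Then a subsequence of $u_{V_k,r_k}$ converges to an
element of $\cU$.
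\label{upper}
\end{lemma}

\begin{proof}
Let $\cH_\ell$ be the space of spherical harmonics of degree $\ell$, let
$\mu_\ell:=\ell(\ell+1)$, and let $i_\ell$ be the modified spherical Bessel
function. Its standard integral representations give, for $\sigma\geq0$,
\begin{equation}
|i_\ell(z)|\leq\rme^{\sigma}\ \mbox{ for all }\ell,\qquad
|i_\ell(z)|\leq\rme^{-\ell}\ \mbox{ if }\ell\geq10|z|.
\label{ib}
\end{equation}
Write $\rho=|x|$, and let $\cE(z)$ map $Y\in\cH_\ell$ to
$Yi_\ell(z\rho)/i_\ell(z)$. This operator solves the Dirichlet problem for
$\Delta-z^2$ in the ball, and comparison with the harmonic extension gives
$\|\cE\|\leq1+|z|/\sigma$. Transposes always refer to the pairing $\int ff'$.
The addition theorem says that
\[
G(-z)-G(z)=\cE A\cE^T,\qquad
A|_{\cH_\ell}=A_\ell:=2(-1)^\ell z\,i_\ell(z)^2.
\]
If $\sigma\geq0$ then $G(z)$ has bounded Hilbert--Schmidt norm and
$\|G(z)\|\leq C/|z|$ \cite[Th.~1]{Z4}. For large $z$ of this kind we deduce
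that $\log|D_V(-z)|=O(1)$ and
\begin{equation}
D_V(z)=D_V(-z)\,\rme^{-z\int V/2\pi}\det(I+AT_V),\quad
T_V:=\cE^T(I+VG(z))^{-1}V\cE.
\label{fact}
\end{equation}
Estimating the determinant by the singular values of $G(-z)-G(z)$ gives
\[
\log|D_V(z)|\leq C|z|+\sum_\ell(2\ell+1)
\log\Big(1+C|z|\int_0^1|i_\ell(z\rho)|^2\rho^2\rmd\rho\Big).
\]
This is $O(|z|^3)$ by (\ref{ib}), so a subsequence converges to a symmetric
subharmonic function which vanishes for $\sigma<0$. The integral is at most
$\|\cE\|^2|i_\ell(z)|^2$. By Debye's formula \cite[Ch.~10]{Ol},
\begin{equation}
r^{-1}\log|i_\ell(rz)|-\Re\phi(z,\ell/r)\to0
\label{debye}
\end{equation}
uniformly for $(z,\ell/r)$ in compact subsets of $\C_+\times(0,\infty)$.
Hence the limit is at most $U$.
\end{proof}

Let $\cV$ be the Fr\'echet space of real $C^\infty$ functions on $\R^3$
supported in the closed unit ball. In finite sets of points we allow
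repetitions. Our main results are as follows.

\begin{theorem}
For every symmetric compact set $\cK\subset\C_+\setminus\R$ there is a $c>0$
with the following property. If $\cN\subset\cV$ is open and non-empty and $r$
is large enough, then for every symmetric set $\cZ\subset r\cK$ of at most
$cr^3$ points there is a $V\in\cN$ whose resonances in $r\cK$, counted with
multiplicity, are exactly the points of $\cZ$.
\label{exact}
\end{theorem}

\begin{theorem}
For all $V$ in a dense $G_\delta$ subset of $\cV$ the set of limit points of
$u_{V,r}$ as $r\to\infty$ is the whole of $\cU$.
\label{limits}
\end{theorem}

Both are deduced from the next theorem, in which $0<\e<1/10$ and
\[
\cG:=\{z:\sigma>3\e,\ |z|<1/\e\}.
\]

\begin{theorem}
Given $\e$, $c_1>0$ and a non-empty open set $\cN\subset\cV$, the following
holds for all large $r$. Let $\Phi$ be symmetric and subharmonic in $\C_+$,
with
\begin{equation}
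\begin{gathered}
\Phi\leq(1-c_1)U\ \mbox{ for }\sigma\geq\e,\qquad
\Phi\leq-c_1\ \mbox{ for }\sigma=\e,\\
\Phi\geq c_1\ \mbox{ near }\partial\cG.
\end{gathered}
\label{Phi}
\end{equation}
Let $q$ be real and analytic in $\C_+$, with
$\log|q|\leq\e^2r^2(\sigma-2\e r)/50$. Then there is a $V\in\cN$ such that
$D_V=(q+f)\Pi$ in $r\cG$, where $f$ and $\Pi$ are analytic,
\begin{equation}
\int_{r\cG}|f(z)|^2\rme^{-2r^3\Phi(z/r)}\,\rmd^2z\leq1,
\label{L2}
\end{equation}
$\log|\Pi|\leq r^{5/2}$, and $\Pi$ has no zeros with $|\Im z|\geq1$.
\label{approx}
\end{theorem}

Below, $B_\cZ(z):=\prod_{\zeta\in\cZ}(z-\zeta)/(z+\bar\zeta)$.

\begin{proof}[Proof of theorem~\ref{exact}]
Choose $\e$ so that $\cK\subset\cG$, and $0<c_2\leq\e^2/100$ so that
$c_2\sigma\leq U/2$ for $\sigma\geq\e$. Put
\[
q(z):=B_\cZ(z)\,\rme^{\e^2r^2(z-2\e r)/50},\qquad
\Phi(z):=c_2(\sigma-2\e)+r^{-3}\log|B_\cZ(rz)|.
\]
The last term is negative or zero, and is $O(c)$ near $\partial\cG$. Hence
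(\ref{Phi}) holds with $c_1=c_2\e/4$ if $c$ is small. By (\ref{L2}) the
function $f/B_\cZ$ is analytic, and by the mean value inequality it is at
most $\exp(c_2r^2(\sigma+1-2\e r))$ in modulus on $r\cK$. This is less than
$|q/B_\cZ|$, so $D_V/B_\cZ$ has no zeros in $r\cK$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{limits}]
Fix $V_0\in\cV$ and let $\cU_0\subset\cU$ be the closed set of all limits of
$u_{V_k,r_k}$ with $V_k\to V_0$ and $r_k\to\infty$. We claim that every
$u\in\cU$ lies in $\cU_0$. If $u$ is replaced in $\C_+$ by
$\max(u,U-j\,\Re z^{-1})$ one obtains elements of $\cU$ which decrease to $u$
as $j\to\infty$. We may thus assume that $u\geq0$ for large $|z|$.

Let $u_\e$ be obtained from $(1-3\e)u(z-4\e)$ by convolution with a radial
mollifier of radius $\e^3$. For small $\e$ it vanishes when
$\sigma\leq7\e/2$, and $u_\e\leq(1-2\e)U$ by (\ref{U}). Put
$\Phi_0:=u_\e+\e^4(\sigma-2\e)$, and let $\fm$ be the restriction of
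$\fm_{u_\e}$ to $|z|\leq1/2\e$. Choose symmetric sets
$\cZ_r\subset r\,{\rm supp}\,\fm$ such that
$r^{-3}\sum_{\zeta\in\cZ_r}\delta_{\zeta/r}\to\fm$, and put
\[
\Phi_r(z):=\Phi_0(z)-\int\log\Big|\frac{z-\zeta}{z+\bar\zeta}\Big|\,
\fm(\rmd\zeta)+r^{-3}\log|B_{\cZ_r}(rz)|.
\]
These functions are subharmonic and tend to $\Phi_0$ uniformly away from the
support of $\fm$, and $\Phi_r\leq\Phi_0+o(1)$ by the lemma of Hartogs. They
therefore satisfy (\ref{Phi}) for large $r$, with a fixed $c_1$.
Theorem~\ref{approx} with $q=0$ yields $V_r\to V_0$ such that $D_{V_r}$
vanishes on $\cZ_r$ and $u_{V_r,r}\leq\Phi_0+o(1)$ locally uniformly in
$\cG$. Hence some $u'_\e\in\cU_0$ is at most $\Phi_0$ in $\cG$ and has Riesz
measure at least $\fm$. A limit $u'\in\cU_0$ of these functions as $\e\to0$
satisfies $u'\leq u$ and $\fm_{u'}\geq\fm_u$ on $\C$. Thus $u'-u$ is
subharmonic and bounded above, hence constant, and so $u'=u$.

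The map $V\to u_{V,r}\in L^1_{\rm loc}$ is continuous. It follows that for
each $u\in\cU$ and each $k$ the set of $V$ such that
$\int_{|z|<k}|u_{V,r}-u|<1/k$ for some $r>k$ is open and dense. We intersect
these sets over all integers $k$ and a countable dense set of $u$, and use
lemma~\ref{upper} for the opposite inclusion.
\end{proof}

\section{Reduction to a matrix problem}
\label{s3}

We begin the proof of theorem~\ref{approx}. Put $\kappa:=10^{-3}$, define $R$
by $r=R^{1-\kappa}$, and let
\begin{gather*}
\ell_*:=R^{1-2\kappa},\quad r_0:=R^{1-3\kappa},\quad y:=R^{1-4\kappa},\quad
b:=R^{1-9\kappa},\quad L:=60R,\\
m:=R^{0.75},\quad n:=R^{0.76},\quad\nu:=R^{0.8},\\
K:=R^{\log R},\quad\delta:=\exp(-2R^{0.9}),\quad\eta:=\rme^{-2y},
\end{gather*}
integer parts being understood where necessary. The number $R$ is always
large, and the positive constants $C,c$ do not depend on it. For real
$j\in[0,6]$ put
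\[
\Omega_j:=\{z:\sigma>y+jb,\ r_0+jb<|z|<5R-jb\}.
\]

By dilation and polynomial approximation, $\cN$ contains a potential $V_0$
which is a real polynomial times a radial cut-off function supported in the
open ball. Taking the latter in a suitable Gevrey class we have
\begin{equation}
|\hat V_0(\xi)|\leq C\exp(|\Im\xi|-|\Re\xi|^\gamma),\qquad
\gamma:=1-\kappa/2.
\label{gev}
\end{equation}

Let $\cP:=\bigoplus_{\ell\leq L}\cH_\ell$, $N:=\dim\cP$, $\cH:=\cH_m$ and
$a:=\eta A|_\cP$. If $z\in\Omega_0$ and $\|V-V_0\|_\infty\leq1$ then
$\|T_V\|\leq R^C$, while $A$ has trace norm at most $\rme^{-L}$ on
$\cP^\perp$. Taking a Schur complement in (\ref{fact}) we obtain
\begin{equation}
D_V=\rme^{O(R)}\det(aM),\qquad M=a^{-1}+\eta^{-1}T_V+O(\rme^{-R}).
\label{red}
\end{equation}
Here $\rme^{O(R)}$ is an analytic function without zeros, $T_V$ is compressed
to $\cP$, and $M=M^T$ is real and analytic. The last error term has Lipschitz
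constant $O(\rme^{-R})$ as a function of $V\in L^\infty$.

\begin{lemma}
Let $\psi_\ell(z):=zi_\ell(z)$ and $\theta:=y/200R^2$. If $\sigma\geq y/2$,
$|z|\leq6R$ and $\ell\leq k\leq L+1$ then
\begin{gather}
z\psi_\ell'/\psi_\ell=\sqrt{z^2+\mu_\ell}+O(R/y),\label{b1}\\
|i_k|^2\leq R^C\rme^{-\theta(k^2-\ell^2)}|i_\ell|^2,\label{b2}\\
|i_\ell|\geq R^{-C}\rme^\sigma\big(1+(2\ell+1)/|z|\big)^{-\ell}\qquad
(\ell\leq L).\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
The zeros of $\psi_\ell$ are imaginary, so $f:=\psi'_\ell/\psi_\ell$ has
positive real part in $\C_+$, and hence $|f'|\leq|f|/\sigma$. Also
$(zf)^2=z^2+\mu_\ell-z^2f'$ and $|z^2+\mu_\ell|\geq\sigma|z|$. This gives
(\ref{b1}) up to a sign, which is fixed by continuity from the real axis.

The recurrence $i_{\ell-1}-i_{\ell+1}=(2\ell+1)i_\ell/z$ shows that
\[
p_\ell:=\Re(i_{\ell-1}\bar i_\ell)=\sum_{j\geq\ell}\theta_j|i_j|^2,\qquad
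\theta_j:=(2j+1)\Re z^{-1}.
\]
From $\theta_{\ell+1}|i_{\ell+1}|^2\leq p_{\ell+1}\leq|i_\ell i_{\ell+1}|$ we
get $p_{\ell+1}\leq|i_\ell|^2/\theta_{\ell+1}$, so $p_\ell$ and $|i_\ell|^2$
agree up to a factor $R^C$. Moreover
$p_\ell-p_{\ell+2}\geq2\theta_\ell|i_\ell i_{\ell+1}|\geq2\theta_\ell
p_{\ell+2}$, and iteration gives (\ref{b2}). Finally (\ref{b3}) follows by
running the recurrence down to $i_0=z^{-1}\sinh z$, starting from
$|i_{\ell+1}|\leq R^C|i_\ell|$.
\end{proof}

Since $\Re\sqrt{z^2+\mu_\ell}\geq\sigma$, formula (\ref{b1}) implies that for
$z\in\Omega_0$, $\ell\leq L$ and $1/2\leq\rho\leq1$
\begin{equation}
\Big|\frac{\psi_\ell(z\rho)}{\psi_\ell(z)}\Big|\leq\rme^{-\sigma(1-\rho)/2},
\qquad\Big(\frac{\sigma}{|z|}\Big)^{1/2}\leq
\Big|\frac{a_\ell'}{a_\ell}\Big|\leq R^{4\kappa}.
\label{decay}
\end{equation}
It also implies that the first quotient is bounded for complex $\rho$ with
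$|\rho-1|\leq1/R$. Together with the bound for the Dirichlet problem in a
smaller ball, (\ref{decay}) gives $\|V_0\cE|_\cP\|\leq\rme^{-c\sigma}$.

We expand $T_0:=T_{V_0}=\sum_{j\geq1}T^{(j)}$, where
$T^{(j)}:=\cE^TV_0(-GV_0)^{j-1}\cE$. In $\Omega_0$ one has
$\|T^{(j)}\|\leq R^{C-j}$. Because of the form of $V_0$, the operator
$T^{(j)}$ only couples degrees which differ by at most $Cj$.

\begin{lemma}
Let $z\in\Omega_0$. If $\sigma\geq y\log R$ then the compression of
$\eta^{-1}T_0$ to $\cP$ has norm at most $\rme^{-y}$. Otherwise
$\||A|^{1/2}T^{(j)}|A|^{1/2}\|\leq R^{-j/2}$. For $z\in\Omega_1$ the operator
$a^{-1}+\eta^{-1}T_0:\cH\to\cP$ has norm at most $\rme^{-b}$.
\label{plant}
\end{lemma}

\begin{proof}
The first statement follows from the bound on $V_0\cE$. For the second we may
write $iz=k+i\sigma$, where $k\geq r_0/2$ and $\sigma\leq k^\gamma/4$. Since
$4\pi i_\ell(z\rho)Y=\int\rme^{z\omega\cdot x}Y(\omega)\rmd\omega$, we have to
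estimate $C^j|z|$ times the norm of the operator on the sphere with kernel
\[
\int\prod_{p=1}^j\hat V_0(\xi_{p-1}-\xi_p)\prod_{p=1}^{j-1}
\frac{\rmd\xi_p}{\xi_p^2+z^2},\qquad\xi_0=iz\omega,\quad\xi_j=-iz\omega'.
\]
Deform each radial integral by $\xi\to\xi+i(\sigma-1)\xi/\max(|\xi|,k)$. No
pole is crossed, and afterwards $|\xi_p^2+z^2|\geq k$. If
$d:=|\Re(\xi_{p-1}-\xi_p)|$ then
\[
|\Im(\xi_{p-1}-\xi_p)|\leq2+\min(2\sigma,\sigma d/k)\leq2+d^\gamma/2.
\]
By (\ref{gev}) the kernel is at most $C^jk^{1-j}$ times the $j$-fold
convolution power of $\exp(-|\xi|^\gamma/2)$, evaluated at
$k(\omega+\omega')$. Schur's test bounds the norm by $C^jk^{-1-j}$, as
required.

For $z\in\Omega_1$ and $\ell\leq2y$ we have
$|a_\ell|\geq R^{-C}4^{-\ell}\rme^{2b}$ by (\ref{b3}). This deals with
$a_m^{-1}$. When $\sigma<y\log R$ it also bounds the $(\ell,m)$ block of
$\eta^{-1}T_0$ by $R^{C-c|\ell-m|}2^{\ell+m}\rme^{-2b}$. For $\ell>2y$ that
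block is at most $\eta^{-1}R^{C-c(\ell-m)}$. The last statement follows.
\end{proof}

\section{Rapidly oscillating potentials}
\label{s4}

Let $L_1,L_2,L_3$ be the real vector fields which generate rotations. An
\emph{array} $B$ is a family of real spherical polynomials $b_{j\alpha}$ of
degree at most $2L$, indexed by $0\leq j\leq n$ and by words $L^\alpha$ of
length at most $n$ in these fields. We put
$|B|:=\sum\|b_{j\alpha}\|_\infty$, and denote by $B(z)$ the symmetric part of
the compression of $\sum z^{2j}b_{j\alpha}L^\alpha$ to $\cP$. Bernstein's
inequality gives $\|B(z)\|\leq R^{Cn}|B|$ in $\Omega_0$. It also shows that
moving coefficients to the left of the vector fields costs at most a factor
$R^{Cn}$.

\begin{theorem}
There is an affine map $B\to V_B\in\cV$ such that, whenever
$|B|\leq\delta^{1/2}$, one has $V_B\in\cN$ and the matrix (\ref{red}) of
$V_B$ is given in $\Omega_0$ by
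\[
M_B=a^{-1}+\eta^{-1}T_0+Q+B(z)+E_B.
\]
Here $Q$ is real, analytic and independent of $B$, and acts on $\cH_\ell$ as
a scalar $Q_\ell=(\mu_m-\mu_\ell)(1+o(1))$; in particular $Q_m=0$. Moreover
\[
\|E_0\|\leq\rme^{-cy},\qquad\|E_B-E_{B'}\|\leq\rme^{-\nu}|B-B'|.
\]
\label{osc}
\end{theorem}

\begin{proof}
Let $f,f'\in\cP$ be unit vectors, and put $u:=\cE f$, $u':=\cE f'$,
$G_0:=(-\Delta+V_0+z^2)^{-1}$ and $\tilde u:=u-G_0V_0u$. Then
$\|\tilde u-u\|\leq\rme^{-c\sigma}$, and the resolvent identity gives
\begin{equation}
f'^{T}(T_{V_0+W}-T_0)f=\int\tilde u'\,(W-WG_0W+\cdots)\,\tilde u.
\label{born}
\end{equation}
Call a function on the layer $1-R^{-2}<\rho<1$ \emph{tame} if its derivatives
of each order $j\leq R^2$ are bounded by $R^{C(j+1)}$. The functions $u$ and
$\tilde u$ are tame, because they solve $\Delta u=z^2u$ and have norm at most
$R^C$ within distance $1/R$ of the sphere. By rescaling a Gevrey function we
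obtain a tame radial cut-off $\chi$, compactly supported in the layer and
equal to $1$ for $1-R^{-3}\leq\rho\leq1-R^{-5}$.

Take a product Gauss rule for the mean over the sphere, exact up to degree
$2R$ and invariant under $\omega\to-\omega$. Its weights and the distances
between its nodes are at least $R^{-C}$. Let $\xi$ range over the vectors
$K\omega/\tau$, where $\omega$ is a node and $\tau=1+j/\nu$, $0\leq j\leq\nu$,
and let $c_\xi^2$ be the weight of $\omega$. For $J\leq R$ put
\[
\Psi_\xi^J:=\sum_{j\leq J}|\xi|^{-2-2j}(2i\xi\cdot\nabla+\Delta-z^2)^j.
\]
Let $F,F'$ be tame and compactly supported in the layer. Applying
$-\Delta+V_0+z^2$ to $\rme^{i\xi\cdot x}\Psi^J_\xi F$, and integrating by
parts, we find that
\begin{equation}
\begin{gathered}
\int\rme^{-i\xi'\cdot x}F'\,G_0(\rme^{i\xi\cdot x}F)=
\delta_{\xi\xi'}\int F'\,\Psi^J_\xi F+O((R^C/K)^J),\\
\int\rme^{i\xi\cdot x}F=O(\rme^{-R}).
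\end{gathered}
\label{parts}
\end{equation}
We shall put $V_B:=V_0+W_0+W_1+W_B$.

\emph{Construction of $Q$.} Let
$W_0:=\alpha\chi\sum c_\xi\rme^{i\xi\cdot x}$, with $\alpha>0$ to be chosen.
The mean of $(\omega\cdot\nabla)^{j}$ is $\Delta^{j/2}/(j+1)$ for even $j$
and zero for odd $j$. Hence
\[
\sum_\xi c_\xi^2\Psi_\xi^R=\sum_{p\leq R}m_pK^{-2-2p}\pi_p(\Delta,z^2),\qquad
m_p:=\sum_\tau\tau^{2+2p},
\]
where $\pi_p$ is homogeneous of degree $p$ with coefficients $O(C^p)$, and
\[
\pi_0=1,\qquad\pi_1=-\tfrac13(\Delta-z^2)-\tfrac43z^2.
\]
The resulting form is invariant under rotations, so let $f=f'$ be a real
element of $\cH_\ell$. Then $u=f\psi/\rho$, where
$\psi(\rho):=\psi_\ell(z\rho)/\psi_\ell(z)$ satisfies $\psi''=w_\ell\psi$
with $w_\ell:=z^2+\mu_\ell\rho^{-2}$. Thus
$(\psi^2)'''=4w_\ell(\psi^2)'+2w_\ell'\psi^2$. For smooth $v$ vanishing near
$\rho=1$, multiplication by $\int_\rho^1v$ and integration by parts give
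\[
z^2\int_{1/2}^1v\psi^2\rmd\rho=\int_{1/2}^1({\mathcal T}_\ell v)\psi^2\rmd\rho
+O(\rme^{-c\sigma}\|v\|_{C^1}),
\]
\[
{\mathcal T}_\ell v:=\tfrac14v''-\mu_\ell\Big(\rho^{-2}v+\rho^{-3}\int_\rho^1v\Big),
\]
the boundary terms being estimated by (\ref{decay}). We use the differential
equation to remove higher derivatives of $\psi$, integrate $\psi\psi'$ by
parts, and then remove the powers of $z^2$ by this formula. The result is
\[
\int\chi u\,\pi_p(\Delta,z^2)\chi u=\int_{1/2}^1v_{p\ell}\psi^2\rmd\rho
+O(R^{C(p+1)}\rme^{-c\sigma}).
\]
The functions $v_{p\ell}$ are real, independent of $z$, vanish near $1$, and
have $j$th derivatives $O(R^{C(p+j+1)})$ for fixed $j$. Explicitly,
$v_{0\ell}=\chi^2$ and
$v_{1\ell}=\frac13\chi'^2-\frac43{\mathcal T}_\ell\chi^2$. Let $W_1$ be
$\alpha^2\sum m_pK^{-2-2p}v_{pm}$, cut off smoothly between $\rho=1/2$ and
$\rho=3/4$. Then $\int u(W_1-W_0G_0W_0)u$ equals
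\[
\eta Q_\ell:=\alpha^2\sum_{p\geq1}m_pK^{-2-2p}
\int_{1/2}^1(v_{pm}-v_{p\ell})\psi^2\rmd\rho
\]
up to $O(\alpha^2\rme^{-c\sigma})$. Clearly $Q_m=0$. Since $\psi=1+O(1/R)$ on
the layer and $\int_{1/2}^1|\psi|^2\leq1/\sigma$, the term $p=1$ is
\[
\Big(\tfrac43\alpha^2m_1K^{-4}\int\chi^2\rmd\rho\Big)(\mu_m-\mu_\ell)(1+o(1)).
\]
For $\ell\neq m$ the other terms are smaller by a factor $R^C/K^2$. We choose
$\alpha$ to make the first bracket equal to $\eta$, so that
$\rme^{-y}\leq\alpha\leq K^3\rme^{-y}$.

\emph{Construction of $W_B$.} Let $F$ be analytic for $|\rho-1|\leq1/R$ and
bounded there by $1$. For $R^{-4}\leq h\leq2R^{-4}$ its difference of order
$\nu+1$ with step $-h$ at $\rho=1$ is $O(R^{-2\nu})$. Averaging over $h$
against a Gevrey function, we obtain a real function $\varrho$ such that
$\int\varrho F\rmd\rho=F(1)+O(R^{-2\nu})$. It is supported in the interior of
$\{\chi=1\}$, and $2^{-\nu}\varrho$ is tame. Since
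$z^{2j}\cE L^\alpha f=\Delta^jL^\alpha u$, it follows that
\[
\sum z^{2j}\int b_{j\alpha}f'L^\alpha f\,\rmd\omega=
\sum_{|\beta|\leq3n}\int b_\beta\,u'\partial^\beta u\,\rmd x+O(R^{-\nu}|B|).
\]
Here the $b_\beta$ are real, linear in $B$, supported with $\varrho$, and
tame after division by $R^{C\nu}|B|$.

The coefficients of a polynomial of degree $\nu$ on $\R^3$ are bounded by
$R^{C\nu}$ times its maximum over the points $\tau\omega$. To see this,
separate its homogeneous parts by interpolation in $\tau$, and compute their
norms on the sphere by the Gauss rule. Since $\xi/|\xi|^2=\tau\omega/K$,
duality provides numbers $d_{\xi\beta}=O(K^{3n}R^{C\nu})$ such that
\[
\sum_\xi d_{\xi\beta}\sum_{j\leq\nu}(2i|\xi|^{-2}\xi\cdot\nabla)^j=\partial^\beta.
\]
By averaging we may assume that $d_{-\xi,\beta}=\bar d_{\xi\beta}$. Put
\[
W_B:=-\frac{\eta}{2\alpha}\sum_{\xi,\beta}c_\xi^{-1}|\xi|^2d_{\xi\beta}\,
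b_\beta\,\rme^{-i\xi\cdot x}.
\]
On the support of $b_\beta$ the operator $\Delta-z^2$ annihilates all
derivatives of $\chi u$. Hence (\ref{parts}) with $J=\nu$ gives
\[
-\int u'(W_BG_0W_0+W_0G_0W_B)u=\eta f'^TB(z)f+O(\eta R^{-\nu}|B|).
\]

\emph{Remainders.} We have $\|W_0\|_\infty\leq\alpha R^C$,
$\|W_1\|_\infty\leq\alpha^2$ and $\|W_B\|_\infty\leq\alpha K^{C\nu}|B|$. Each
derivative costs at most a factor $K^2$, so $V_B\in\cN$. The other
contributions to (\ref{born}) are the terms of first order in $W_0+W_B$,
which are controlled by (\ref{parts}); the errors made in replacing
$\tilde u$ by $u$ above; the terms of order $\alpha^3$ and higher; and the
term quadratic in $W_B$. After division by $\eta$, the first three are
$O(\rme^{-cy})$ and so are their Lipschitz constants in $B$. The same is true
of the error in (\ref{red}). The last vanishes at $B=0$ and has Lipschitz
constant $K^{C\nu}\delta^{1/2}\leq\rme^{-2\nu}$.
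\end{proof}

\section{An approximate resonance solution}
\label{s5}

\subsection{Differential operators on the sphere}

Let $Y_0,\ldots,Y_{2m}$ be a real orthonormal basis of $\cH$, and let
$\Delta_S$ be the Laplacian on the sphere.

\begin{lemma}
{\rm (i)} If $S$ is a real symmetric matrix on $\cP$, there is an array $B$,
free of $z$ and linear in $S|_\cH$, such that $B=S$ on $\cH$ and
$|B|\leq R^{Cn}\|S|_\cH\|$.

{\rm (ii)} If $\ell,\ell'\leq L$, every real bilinear form of norm at most $1$
on $\cH_\ell\times\cH_{\ell'}$ can be written as
$\int(b_0f+\sum b_iL_if)f'$, where the $b_i$ are real spherical polynomials
of degree at most $2L$ which are bounded by $R^C$.
\label{sphere}
\end{lemma}

\begin{proof}
(i) The spectral projections of $L_3$ in $\cH$ are Lagrange polynomials in
$L_3$, and the non-zero matrix elements of the raising and lowering operators
lie between $1$ and $Cm$. On taking real parts we see that the matrix unit
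$Y_jY_i^T$ is the restriction to $\cH$ of a real polynomial $E_{ji}$ in the
fields, of degree $O(m)$ and with coefficients $O(R^{Cm})$. Since
$\sum Y_j^2=(2m+1)/4\pi$, the operator
$\Lambda_i:=4\pi(2m+1)^{-1}\sum_jY_jE_{ji}$ maps $Y_k$ to the constant
$\delta_{ik}$. Write the part of $SY_i$ orthogonal to $\cH$ as
$(\Delta_S+\mu_m)f_i$, and put
$X:=(\Delta_S+\mu_m)\sum f_i\Lambda_i$. Then $X^T$ vanishes on $\cH$, so the
operator $2X+\sum(Y_j^TSY_i)E_{ji}$ provides the array.

(ii) Let $\pi$ be the multiplication map on $\cH_\ell\otimes\cH_{\ell'}$. By
duality it is enough to prove that
\[
\|\pi F\|^2+\sum_i\|\pi(L_i\otimes I)F\|^2\geq R^{-C}\|F\|^2.
\]
Both sides are invariant under rotations, and each degree $j$ with
$|\ell-\ell'|\leq j\leq\ell+\ell'$ occurs once in the tensor product. We may
therefore take $F$ to be the zonal unit vector $F_j$ of degree $j$. We use
two classical formulae for the coupling of angular momenta \cite{Ed,CS}. If
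$\ell+\ell'+j=2p$ is even and $\beta_k:=\binom{2k}{k}$ then
\[
\|\pi F_j\|^2=\frac{(2\ell+1)(2\ell'+1)}{4\pi}\,
\frac{\beta_{p-\ell}\beta_{p-\ell'}\beta_{p-j}}{(2p+1)\beta_p}\geq R^{-C}.
\]
If the sum is odd then $j<\ell+\ell'$, and we are reduced to the even case by
\begin{multline*}
|\langle(L_3\otimes I)F_j,F_{j+1}\rangle|^2\\
=\frac{((j+1)^2-(\ell-\ell')^2)((\ell+\ell'+1)^2-(j+1)^2)}{4(2j+1)(2j+3)}
\geq R^{-C}.\qedhere
\end{multline*}
\end{proof}

\subsection{Interpolation}

We identify subsets of $\C_+$ with their images under $t=z^2$. In the
$t$-plane $\partial\Omega_2$ has length $O(R^2)$ and its distance from
$\Omega_3\cup\partial\Omega_1$ is at least $by$. Replace the integral in
\[
3-\frac{3}{2\pi i}\oint_{\partial\Omega_2}\frac{\rmd t'}{t'-t}
\]
by a symmetric trapezoidal sum with about $R^{0.04}$ roughly equidistant
nodes, no two closer than $1$. This gives a real rational function $x_0$ of
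$t$, with $|x_0|\leq1/2$ on $\Omega_3$ and $|x_0|\geq2$ on
$\partial\Omega_1$. Its residues have moduli between $R^{-C}$ and $R^C$, so
points at which $|x_0|\leq2$ are at distance at least $R^{-C}$ from its
poles. Let $x=p_1/p_0$ be the power of $x_0$ with exponent $R^{0.7}$, the
polynomial $p_0$ being monic, and put
\[
\cD_j:=\{z\in\Omega_1:|x|<j\}\quad(1\leq j\leq8),\qquad
g:=\sum_{i=0}^{2m}x^iY_i.
\]
The polynomials $p_0,p_1$ have degree less than $n/2$ and coefficients
$O(R^{Cn})$, and $|p_0|\geq R^{-Cn}$ on $\cD_8$. Also
$\Omega_3\subset\cD_1$, and for fixed $j<j'$ the distance from $\cD_j$ to the
complement of $\cD_{j'}$ is at least $R^{-C}$.

In the next two lemmas $S=S^T$ is a bounded real analytic matrix function on
$\cD_2$, and $\|S\|_\cH$ is the supremum of the norm of its restriction to
$\cH$.

\begin{lemma}
There is an array $\cS S$, linear in $S$, with $|\cS S|\leq R^{Cn}\|S\|_\cH$
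and
\[
\|((\cS S)(z)-S(z))g\|\leq\exp(-R^{1.45})\|S\|_\cH\qquad(z\in\Omega_3).
\]
\end{lemma}

\begin{proof}
For $|\zeta|,|\zeta'|\leq1$ put $g_\zeta:=\sum\zeta^iY_i$,
$p:=(p_1-\zeta p_0)(p_1-\zeta'p_0)$ and
\[
S_{\zeta\zeta'}(t):=\frac1{2\pi i}\oint S(t')\,
\frac{p(t')-p(t)}{p(t')(t'-t)}\,\rmd t'.
\]
The integral is over a symmetric polygonal cycle of length at most $R^C$ in
$\cD_2$ which surrounds $\cD_{3/2}$. This is a polynomial in $t$ of degree
less than $n$, whose coefficients are analytic in $\zeta,\zeta'$, unchanged
when these are exchanged, and bounded on $\cH$ by $R^{Cn}\|S\|_\cH$. It
equals $S(t)$ if $t\in\Omega_3$ and $\zeta=x(t)$.

Define a real symmetric matrix polynomial $\tilde S(t)$ on $\cP$ as follows.
The entry $Y_j^T\tilde SY_i$ is the Taylor coefficient of $\zeta^i\zeta'^j$
in $g_{\zeta'}^TS_{\zeta\zeta'}g_\zeta$. The part of $\tilde SY_i$ orthogonal
to $\cH$ is the coefficient of $\zeta^i$ in the corresponding part of
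$S_{\zeta0}g_\zeta$. The remaining block is zero. Then $\tilde Sg$ differs
from $Sg$ only by the tails $i>2m$ of these Taylor series at $\zeta=x(t)$.
They are at most $R^{Cn}|x|^{2m}\|S\|_\cH$, and $|x_0|\leq1/2$. It remains to
apply lemma~\ref{sphere}(i) to the coefficients of $\tilde S$.
\end{proof}

\begin{lemma}
Let $\|S\|\leq\delta^2$, and let $B^0$ be an array with $B^0(z)g=0$ and
$|B^0|\leq\delta\rme^{\nu/4}$. Then there is a potential in $\cN$ whose
matrix $M$ satisfies
\begin{gather}
\|(M-S)g\|\leq\exp(-R^{1.45})\quad\mbox{in }\Omega_3,\label{null}\\
M=a^{-1}+\eta^{-1}T_0+Q+B^0(z)+E,\quad\|E\|\leq\delta\rme^{-\nu/2}
\quad\mbox{in }\Omega_0.\label{form}
\end{gather}
The error $E$ has Lipschitz constant at most $\rme^{-\nu/2}$ in $B^0$ and at
most $R^{Cn}$ in $S$.
\label{stuck}
\end{lemma}

\begin{proof}
By lemma~\ref{plant} and theorem~\ref{osc} the map
\[
B\to B^0+\cS(S-a^{-1}-\eta^{-1}T_0-E_B)
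\]
takes the ball $|B|\leq2\delta\rme^{\nu/4}$ into itself and has Lipschitz
constant $R^{Cn}\rme^{-\nu}$. We take $V_B$ for its fixed point $B$. Then
(\ref{null}) holds because $Qg=B^0g=0$, and the other statements follow from
$E=(B-B^0)(z)+E_B$.
\end{proof}

\section{Separation of zeros}
\label{s6}

Let $P$ be the compression of the matrix (\ref{form}) to the orthogonal
complement of $Y_0$. By (\ref{b3}), $\|P\|\leq\exp(R\log^2R)$ in $\Omega_0$.
We shall choose $B^0$ so that the zeros of $\det P$ away from the real axis
are simple and not too close together. Put $s:=\rme^{-R}$ and $k:=R^{0.6}$.

\subsection{A family of perturbations}

Let $B_*$ be the array obtained by applying lemma~\ref{sphere}(i) to the
coefficients of the quadratic form
$\sum_{i=1}^{2m}(p_0Y_i^Tf-p_1Y_{i-1}^Tf)^2$. It maps $\cH$ to itself and
annihilates $g$. Its compression to $\cH':=\cH\ominus Y_0$ is
$p_0^2(I-xN_0)^T(I-xN_0)$, where $N_0$ is a nilpotent shift, and so has an
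inverse of norm at most $R^{Cn}$ on $\cD_8$.

A \emph{window} $I$ is an interval of integers in $[0,L]$ of length at most
$k$, with $m$ removed. Put $\cP_I:=\bigoplus_{\ell\in I}\cH_\ell$. For
$\ell\in I$ let $\pi_\ell$ be the polynomial of least degree such that
$\pi_\ell(\mu_j)=\delta_{j\ell}$ for $j=m$ and for all $j\geq0$ with
$\dist(j,I)\leq k$. For all other $i\leq L$ we have
\begin{equation}
|\pi_\ell(\mu_i)|\leq\min(R^{Ck},\,R^CC^{\dist(i,I)}).
\label{lagr}
\end{equation}
Indeed $\mu_i-\mu_j=(i-j)(i+j+1)$, and the products of $|i-j|/|\ell-j|$ and
of $(i+j+1)/(\ell+j+1)$ over the consecutive nodes $j\neq\ell$ are bounded by
multinomial coefficients of order $O(k+|i-\ell|)$.

Let $v$ run over the sums $e_i+e_j$, $i\leq j$, where the $e_i$ form a real
orthonormal basis of $\cP_I$. The matrices $vv^T$ are a basis of the
symmetric matrices on $\cP_I$. Represent the $(\ell,\ell')$ block of $vv^T$
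as in lemma~\ref{sphere}(ii), substitute $\pi_\ell(-\Delta_S)f$ and
$\pi_{\ell'}(-\Delta_S)f'$ for $f$ and $f'$, and sum over $\ell,\ell'\in I$.
This defines an array $B_{Iv}$ whose matrix vanishes on $\cH$. We take
\[
B^0:=\delta B_*+\sum_{I,v}\sum_{j=0}^3\vartheta_{Ivj}\,z^{2j}B_{Iv},\qquad
\vartheta_{Ivj}\in[-\delta,\delta].
\]
There are at most $R^C$ parameters and $|B^0|\leq\delta R^{Cn}$, so
lemma~\ref{stuck} applies.

\subsection{The structure of $P$}
\label{struct}

Let $z\in\cD_8$. By (\ref{form}) and lemma~\ref{plant}, the block of $P$ on
$\cH'$ has an inverse of norm at most $\delta^{-1}R^{Cn}$, and its coupling to
$\cP\ominus\cH$ is $O(\delta\rme^{-\nu/2})$. The Schur complement on
$\cP\ominus\cH$ is therefore
\begin{equation}
\begin{gathered}
P^\flat=d^{1/2}(J+Z+Z')d^{1/2},\\
d:=|Q|+|a|^{-1}\geq1,\qquad J:=d^{-1}(Q+a^{-1}),
\end{gathered}
\label{flat}
\end{equation}
where $\|Z'\|\leq\rme^{-\nu}$. Here $Z=0$ if $\sigma\geq y\log R$. Otherwise
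$Z=\sum_{j\geq1}Z_j$, where $\|Z_j\|\leq R^{-j/2}$ and $Z_j$ only couples
degrees differing by at most $Cj$.

Let $I(z)$ be the smallest interval containing all $\ell$ with
$1/3\leq|a_\ell Q_\ell|\leq3$, with $m$ removed. By (\ref{b2}) we have
$R^{-C}\leq|a_\ell|\leq R^C$ on $I(z)$, and
$\dim\cP_{I(z)}\leq R^{1+5\kappa}$. Hence $I(z)$ is a window or is empty. For
$\ell\notin I(z)$, $\ell\neq m$, we have $|J_\ell|\geq1/3$ on a disc of
radius $R^{-C}$ about $z$.

Now consider the strip $|\Im z|\leq1/R$, in which $Z=0$. With the appropriate
sign, $\log(\pm a_\ell Q_\ell)$ is real on the real axis. By (\ref{b1}) its
derivative has real part at least $1$ and modulus $O(R^{4\kappa})$. So for
each $\ell\neq m$ there is a real point $\zeta_\ell$ such that
$|J_\ell(z)|\geq c\min(1,|z-\zeta_\ell|)$ in the strip. Outside the discs of
radius $1/K$ about these points it follows that $\|P^{-1}\|\leq s^{-2}$.
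Comparing $P^\flat$ with $Q+a^{-1}$ by the matrix form of Rouch\'e's theorem,
we see that the discs contain at most $N$ of the zeros of $\det P$ in
$\cD_7$. We call these zeros \emph{axial}. We fix a contour
$\Gamma=\partial\Omega_j$, $3.1\leq j\leq3.9$, which avoids all these discs.

\subsection{Choice of the parameters}

\begin{lemma}
The parameters $\vartheta$ can be chosen so that the following holds when
$S=0$. The non-axial zeros of $\det P$ in $\cD_7$ are simple, and at distance
at least $s^6$ from all other zeros. If $z\in\cD_7$, $|\Im z|\geq R^{-2}$ and
$d_0$ is the distance from $z$ to the nearest zero, then
$\|P(z)^{-1}\|\leq s^{-9}\max(1,1/d_0)$. On $\Gamma$ one has
$\|P^{-1}\|\leq s^{-9}$.
\label{sep}
\end{lemma}

\begin{proof}
Let the parameters be independent and uniformly distributed. Fix
$z_0\in\cD_7$ with $|\Im z_0|\geq R^{-2}$, put $I:=I(z_0)$, and work on a
disc of radius $R^{-C}$ about $z_0$. If $I$ is empty then
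$\|P^{-1}\|\leq s^{-2}$ there. Otherwise let $X$ be the Schur complement of
$P$ on $\cP_I$. Then $\|X\|\leq R^C$, $\|P^{-1}\|\leq s^{-1}(1+\|X^{-1}\|)$,
and $\det X$ has the same zeros as $\det P$.

For $f\in\cP_I$ let $\cL f$ be the vector with $\cP_I$-component $f$ such
that $P\cL f\in\cP_I$. The Neumann series for (\ref{flat}) shows that
$\|\cL\|\leq R^C$, and that for $i\neq m$ the component of $\cL f$ in $\cH_i$
is at most $R^C(R^{-c\,\dist(i,I)}+\rme^{-\nu})\|f\|$. By (\ref{lagr}),
$\pi_\ell(-\Delta_S)\cL f$ therefore differs by $O(\rme^{-k}\|f\|)$ from the
component of $f$ in $\cH_\ell$. Freeze the parameters of all other windows.
The identity
$X_\vartheta-X_{\vartheta'}=\cL_{\vartheta'}^T(P_\vartheta-P_{\vartheta'})\cL_\vartheta$
and lemma~\ref{stuck} give
\[
X_\vartheta-X_{\vartheta'}=\sum_{v,j}(\vartheta-\vartheta')_{Ivj}\,z^{2j}vv^T
+O(\rme^{-k/2}|\vartheta-\vartheta'|),
\]
and this may be differentiated in $z$ at the cost of a factor $R^C$.

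Write $X(z_0)=\sum x_vvv^T$ and $X'(z_0)=\sum x_v'vv^T$. A real cubic
polynomial in $z^2$ is determined by its value and derivative at $z_0$, and
this isomorphism $\R^4\to\C^2$ and its inverse have norms at most $R^C$. Thus
the family $(x_v,x_v')$ is obtained from $\vartheta$ by a map which differs
from the identity by a map with Lipschitz constant $\rme^{-k/3}$, followed by
these isomorphisms and a translation. There are only $R^C$ parameters, so its
law is at most twice the law under which the pairs $(x_v,x_v')$ are
independent and uniform on certain parallelepipeds, all of whose widths lie
between $\delta R^{-C}$ and $\delta R^C$. We estimate probabilities for the
latter law.

Almost surely we can write
\[
\begin{pmatrix}X&v\\v^T&0\end{pmatrix}^{-1}=
\begin{pmatrix}G_v&g_v\\g_v^T&-\varphi_v\end{pmatrix},\qquad
X^{-1}=G_v+\frac{g_vg_v^T}{\varphi_v}.
\]
Here $\varphi_v=1/(v^TX^{-1}v)$, $\varphi_v'=g_v^TX'g_v$ and $v^Tg_v=1$. At
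$z_0$ the quantities $G_v$, $g_v$, $\varphi_v-x_v$ and $\varphi_v'-x_v'$ do
not depend on $(x_v,x_v')$. Similarly $1/(\tilde v^TG_v\tilde v)-x_{\tilde v}$
does not depend on $x_{\tilde v}$, unless $\tilde v^TG_v\tilde v=0$. By
polarization, $\|G_v\|\geq1/s$ has probability at most $R^Cs^2\delta^{-2}$.
Call $z_0$ \emph{singular} if $|\varphi_v(z_0)|\leq s^7$ for some $v$, and
\emph{bad} if for some such $v$ also $\|G_v\|\geq1/s$ or
$|\varphi_v'|\leq s$. These events have probabilities at most
$R^Cs^{14}\delta^{-2}$ and $R^Cs^{16}\delta^{-4}$ respectively.

If $z_0$ is not singular then $\|X^{-1}\|\leq R^Cs^{-7}$ on a disc of radius
$s^7R^{-C}$. Suppose that it is singular but not bad. Then the inverse of the
bordered matrix is $O(R^C/s)$ on a disc of radius $sR^{-C}$, so
$|\varphi_v''|\leq R^Cs^{-3}$ for $|z-z_0|\leq s^5$. In this last disc
$\varphi_v$, and hence $\det X$, has just one zero $z_*$. It is simple,
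$|z_*-z_0|\leq2s^6$, and $\|X^{-1}\|\leq R^Cs^{-3}/|z-z_*|$.

Now let $z_0$ run over a net of mesh $s^7R^{-C}$. It has at most
$R^Cs^{-14}$ points, of which at most $R^Cs^{-7}$ are needed to cover
$\Gamma$ outside the strip. Since $R^Cs^2\delta^{-4}\to0$, with positive
probability no point is bad and none of the latter points is singular.
\end{proof}

From now on $\vartheta$ is fixed.

\section{Construction of a weight}
\label{s7}

Let $P_0$ be the matrix $P$ for $S=0$, and let $z_j$ be the non-axial zeros
of $\det P_0$ in $\cD_6$. By Jensen's inequality on discs of radius $R^{-C}$
there are at most $R^C$ of them. By \emph{the small discs} we mean the
disjoint discs $|z-z_j|\leq s^7$. Let $F_0$ be $\det a\det P_0$ divided by
the monic polynomial formed from all its zeros in $\cD_6$, and put
\begin{gather*}
v_0:=\log|F_0|+\sum_j\log\max(|z-z_j|,s^7),\\
w:=\tfrac12\sum_{\ell\leq L}(2\ell+1)\log(1+|a_\ell|^2).
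\end{gather*}
Both functions are continuous, symmetric and subharmonic in $\cD_6$. By
(\ref{ib}) and (\ref{debye}), $r^{-3}w(rz)\to U(z)$ locally uniformly in
$\C_+$.

\begin{lemma}
Let $\Lambda:=R^{2+6\kappa}$. In $\cD_5$ we have $|v_0-w|\leq\Lambda$, and
$\log|\det a\det P|\leq w+\Lambda$ for every $S$.
\label{vw}
\end{lemma}

\begin{proof}
The space $\cH$ contributes $O(mR)$ to $\log|\det a\det P|$. By (\ref{flat})
this quantity therefore equals
\[
w+O(N\log R)+\log|\det(J+Z+Z')|.
\]
All singular values of $J+Z+Z'$ are at most $2$, and at most
$\dim\cP_{I(z)}$ of them are less than $1/4$. Let $S=0$, and let $z$ lie
outside the small discs and the discs $|z-\zeta_\ell|\leq2/K$. By
section~\ref{s6} the singular values are then at least $\exp(-R\log^3R)$, and
the axial factors contribute $O(N\log K)$. Hence $|v_0-w|\leq\Lambda/2$ at
such points of $\cD_{5.5}$. Inside the excluded discs $v_0$ is harmonic, and
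$w$ varies by less than $1$ on each component of their union.
\end{proof}

The loss $\Lambda$ is too large to be absorbed by (\ref{null}). The point of
the next lemma is that a much smaller loss suffices outside $\Omega_6$.

\begin{lemma}
There is a symmetric subharmonic function $v\leq v_0$ on $\cD_5$ such that
$v\geq v_0-R^{1.2}$ outside $\Omega_6$ and $v(z)=r^3\Phi(z/r)$ in $r\cG$.
\label{weight}
\end{lemma}

\begin{proof}
Choose $C_1$ so that $U\leq C_1\Re z^{-1}$ for $z\in\C_+$, $|z|\leq2/\e$, and
put $h:=C_1r^4\Re z^{-1}$. Let $\chi_1,\chi_2$ be fixed cut-off functions of
$|z|/R$, falling from $1$ to $0$ on $[2,3]$ and on $[1,2]$ respectively. For
$i=1,2$ let $w_i$ be the part of $w$ with $\ell\leq i\ell_*$, and put
\[
h_i:=\min(w-w_i-N,\ \chi_ih)\geq-N.
\]
We need three properties of these functions. All use the fact that if
$w-w_i\geq N$ then $|a_\ell|>2$ for some $\ell>i\ell_*$.

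First, $w-h_i=\max(w_i+N,\,w-\chi_ih)$ is subharmonic. We only have to check
that $\Delta w\geq\Delta(\chi_ih)$ near points with $|z|\geq R$ and
$w-w_i\geq N$. At such a point let $\ell>\ell_*$ be the largest degree with
$|a_\ell|\geq1$. By (\ref{ib}) and the recurrence, $|a_\ell|\leq C$. Hence
(\ref{decay}) gives
\[
\Delta w\geq\frac{2(2\ell+1)|a_\ell'|^2}{(1+|a_\ell|^2)^2}\geq
cR^{-2\kappa}\sigma,\qquad\mbox{while}\quad
|\Delta(\chi_ih)|\leq CR^{-4\kappa}\sigma.
\]

Secondly, $h_1\leq0$ outside $\Omega_6$. This is clear if $|z|\geq3R$. If
$|z|\leq r_0+6b$ it follows from (\ref{ib}). If $\sigma\leq y+6b$ then
(\ref{b2}) gives $|a_\ell|\leq R^C\exp(12b-\theta\ell_*^2)<1$ for
$\ell>\ell_*$.

Thirdly, $h_2>0$ implies $h_1\geq cR^{3-12\kappa}$. Indeed (\ref{b2}) then
gives $\log|a_\ell|\geq\theta\ell_*^2$ for $\ell\leq3\ell_*/2$, so that
$w-w_1\geq c\theta\ell_*^4$; and $\chi_1h=h\geq cR^{3-8\kappa}$.

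Now put $\e_1:=R^{-0.9}$, $\Lambda_1:=4\Lambda/\e_1$ and
\[
v_1:=(1-\e_1)v_0+\e_1(w-h_1-2\Lambda),\qquad v_2:=w-h_2-2\Lambda.
\]
Both are subharmonic and at most $v_0$. Where $h_1<2\Lambda_1$ we have
$h_2\leq0$, and so $v_2\geq v_0-3\Lambda$. Where $h_1>\Lambda_1$ we have
$v_1<v_0-4\Lambda$. We may therefore define a continuous subharmonic function
$v_3\leq v_0$ to be $\max(v_1,v_2)$ on the first set and $v_2$ on the second.
Outside $\Omega_6$ we have $v_3\geq v_1\geq v_0-3\e_1\Lambda\geq v_0-R^{1.2}$.
Also $v_3=w-h_2+O(\Lambda)$, so
\[
r^{-3}v_3(rz)\to\max(0,\ U-C_1\Re z^{-1})
\]
locally uniformly in $\C_+$.

Finally let $\cG':=\{\sigma>\e,\ |z|<C_2\}$, where $C_2>2/\e$ is so large
that $c_1U\geq2C_1\Re z^{-1}$ for $|z|=C_2$. The closure of $r\cG'$ lies in
$\Omega_6$. By (\ref{Phi}) the function $r^3\Phi(z/r)$ is less than $v_3$ on
the boundary of $r\cG'$, greater than $v_3$ near that of $r\cG$, and at most
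$v_0$ in $r\cG'$. We let $v$ be this function in $r\cG$, its maximum with
$v_3$ in the rest of $r\cG'$, and $v_3$ elsewhere.
\end{proof}

\section{Moving the resonances}
\label{s8}

We complete the proof of theorem~\ref{approx} by choosing $S$. Put
$\tau:=\exp(-R^{1.3})$. The first unknown is a bounded real analytic function
$\beta=(\beta_0,\beta_1)$ on $\cD_2$ with $\|\beta\|_\infty\leq\tau$, where
$\beta_0$ is scalar and $\beta_1$ takes values in $\cP\ominus Y_0$. Apply
lemma~\ref{stuck} with
\[
S:=\beta_1Y_0^T+Y_0\beta_1^T+(\beta_0-2\beta_1^Tg)Y_0Y_0^T.
\]
In $\Omega_3$ we then have $g^TMg=\beta_0+e_0$, and the part of $Mg$
orthogonal to $Y_0$ is $\beta_1+e_1$, where $e_0$ and $e_1$ are
$O(\exp(-R^{1.45}))$. Replacing the basis vector $Y_0$ by $g$ does not change
determinants, so
\begin{equation}
\det M=\Sigma\det P,\qquad
\Sigma:=\beta_0+e_0-(\beta_1+e_1)^TP^{-1}(\beta_1+e_1).
\label{sigma}
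\end{equation}

We have $\|P-P_0\|\leq\tau^{1/2}$. By lemma~\ref{sep} and Rouch\'e's theorem,
$\det P$ has one simple zero $z_j'$ within $s^{14}$ of each $z_j$, and no
other zeros in $\cD_5$ with $|\Im z|\geq R^{-2}$. The residue of $P^{-1}$ at
$z_j'$ is $u_ju_j^T$, where
\[
P(z_j')u_j=0,\qquad u_j^TP'(z_j')u_j=1,\qquad\|u_j\|\leq s^{-C}.
\]
As $\beta$ ranges over a convex set, the $u_j$ can be chosen continuous in
$\beta$, and conjugate at conjugate zeros. The function
$\Theta:=F_0\prod(z-z_j')$ satisfies $|\Theta|\leq2\rme^{v_0}$ in $\cD_5$,
and $|\Theta|\geq\rme^{v_0}/2$ outside the small discs.

The other unknowns are numbers $c_j$ with $|c_j|\leq\tau^2$, one for each
$z_j\in\cD_3$, and conjugate at conjugate zeros. All sums over $j$ below
refer to these zeros. Put
\[
y_0:=\sum_j\frac{c_ju_j}{z-z_j'},\qquad
\rho_0:=y_0^TPy_0-\sum_j\frac{c_j^2}{z-z_j'}.
\]
Then $Py_0$ and $\rho_0$ are analytic in $\cD_4$, and are bounded there by
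$\tau^2\exp(R^{1.1})$. Write $P^{-1}e_1=y_1+y_2$, where $y_1$ is the sum of
the principal parts at all poles inside $\Gamma$, the axial ones included.
Outside $\Gamma$ the function $y_1$ is a Cauchy integral over $\Gamma$, and so
is $y_2$ inside $\Gamma$. Moreover $Py_1$ is analytic in $\cD_4$, since it
equals $e_1-Py_2$ inside $\Gamma$. By lemma~\ref{sep} and the maximum
principle, $\|Py_1\|\leq\exp(-R^{1.4})$ in $\cD_4$. The same bound holds in
$\Omega_4$ for the analytic function
\[
e_*:=e_0-(2Py_0+Py_2)^Ty_2.
\]
Our first equation is
\begin{equation}
\beta_1=Py_0-Py_1.
\label{eq1}
\end{equation}
When it holds we have $\beta_1+e_1=P(y_0+y_2)$, and so in $\Omega_4$
\begin{equation}
\Sigma=\beta_0-\rho_0-\sum_j\frac{c_j^2}{z-z_j'}+e_*.
\label{sigma2}
\end{equation}

We next decompose $e_*$. H\"ormander's theorem \cite[Th.~4.4.2]{H2} states
that if $v$ is subharmonic on an open subset of $\C$, then
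$\bar\partial f=\omega$ has a solution with
$\int|f|^2\rme^{-2v}(1+|z|^2)^{-2}\leq\int|\omega|^2\rme^{-2v}$. Let
$\chi\in C_c^\infty(\Omega_4)$ be symmetric and equal to $1$ on $\Omega_5$,
with $|\chi|,|\nabla\chi|\leq1$. Take $v$ from lemma~\ref{weight}, and let
$f$ be the solution of $\bar\partial f=\Theta e_*\bar\partial\chi$ of least
norm in $L^2(\cD_5,\rme^{-2v})$. It depends linearly on the right-hand side,
satisfies $f(\bar z)=\overline{f(z)}$, and is analytic in $\Omega_5$. Since
$\bar\partial\chi$ vanishes in $\Omega_6$,
\begin{equation}
\int_{\cD_5}|f|^2\rme^{-2v}\leq R^C\exp(2R^{1.2}-2R^{1.4})\leq\exp(-R^{1.4}).
\label{f}
\end{equation}

If $\sigma\geq\e r$ then (\ref{b3}) gives $\log|a_\ell|\geq\sigma$ for
$\ell\leq\e r/4$, so $w\geq\e^2r^2\sigma/16$. Elsewhere $w\geq0$. The
hypothesis on $q$ and lemma~\ref{vw} therefore give $|q|\leq\exp(v_0-R^2)$ in
$\cD_5$. Put
\[
\Xi:=\chi e_*-\frac{f+q}{\Theta}.
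\]
Then $\Theta\Xi$ is analytic in $\cD_5$. Since $v\leq v_0$, the square of its
norm in $L^2(\rme^{-2v_0})$ is $O(\exp(-R^{1.4}))$. The function $v_0$ varies
by at most $1$ on discs of radius $s^8$ centred in $\cD_4$. Hence
$|\Xi|\leq\exp(-R^{1.4}/3)$ in $\cD_4$ outside the small discs. It follows
that
\[
\Xi=\sum_j\frac{r_j}{z-z_j'}+\Xi_0,
\]
where $\Xi_0$ is analytic in $\cD_{5/2}$, and both $|r_j|$ and $|\Xi_0|$ are
at most $\exp(-R^{1.4}/4)$. Our remaining equations are
\begin{equation}
\beta_0=\rho_0-\Xi_0,\qquad c_j^2=r_j.
\label{eq2}
\end{equation}

The system (\ref{eq1}), (\ref{eq2}) has the form
$\beta={\mathcal F}(\beta,c)$, $c_j^2=r_j(\beta,c)$, with one complex unknown
$c_j$ for each conjugate pair of zeros. The right-hand sides are continuous.
The map $\mathcal F$ is compact by Montel's theorem, because its values are
bounded and analytic in $\cD_{5/2}$. We have shown that
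$\|{\mathcal F}\|_\infty<\tau$ and $|r_j|<\tau^4$. Hence the homotopy
\[
(\beta,c)\to\big(\beta-\lambda{\mathcal F},\ (c_j^2-\lambda r_j)_j\big),
\qquad0\leq\lambda\leq1,
\]
has no zeros on the boundary of the set $\|\beta\|_\infty<\tau$,
$|c_j|<\tau^2$. At $\lambda=0$ its Leray--Schauder degree is a power of $2$.
The system therefore has a solution.

For this solution (\ref{sigma2}) gives $\Sigma=e_*-\Xi=(q+f)/\Theta$ in
$\Omega_5$. By (\ref{red}) and (\ref{sigma}) the corresponding potential
$V\in\cN$ satisfies
\[
D_V=(q+f)\Pi,\qquad\Pi:=\rme^{O(R)}\,\frac{\det a\det P}{\Theta}.
\]
The function $\Pi$ is analytic in $\Omega_5$ and has only axial zeros.
Lemma~\ref{vw}, with the maximum principle in the small discs, gives
$\log|\Pi|\leq3\Lambda\leq r^{5/2}$ in $r\cG$. Finally (\ref{L2}) follows
from (\ref{f}) and lemma~\ref{weight}. This proves
theorem~\ref{approx}.\qed

\section{Examples}
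\label{s9}

\subsection{Empty regions and multiple resonances}

Taking $\cZ$ empty in theorem~\ref{exact}, we see that a small smooth
perturbation of any $V_0\in\cV$ removes all resonances from $r\cK$. At the
other extreme, any point of $r\cK$ can be made a resonance of multiplicity
$[cr^3/2]$. By lemma~\ref{upper} the power $r^3$ is optimal, both here and in
the theorem.

\subsection{Arbitrary measures}

Let $\fm$ be any finite symmetric positive measure with compact support in
$\{\sigma>4\e\}$; it may, for instance, be carried by a curve or a Cantor
set. Let $u$ equal
\[
c(\sigma-2\e)+c'\int\log\Big|\frac{z-\zeta}{z+\bar\zeta}\Big|\,\fm(\rmd\zeta)
\]
for $\sigma\geq3\e$, the positive part of this expression for
$0<\sigma<3\e$, and zero for $\sigma\leq0$. If $c$ and $c'/c$ are small then
$u\in\cU$. For generic $V$ the rescaled resonances therefore converge to
$c'\fm$ in $\{\sigma>3\e\}$ along some sequence of radii.

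\subsection{The counting function}

Put $c^*:=\max\{\fm_u\{|z|\leq1\}:u\in\cU\}$. The maximum exists by
compactness and upper semicontinuity.

\begin{corollary}
One has $\limsup n_V(r)/r^3\leq c^*$ for every bounded real $V$ supported in
the closed unit ball. For the potentials of theorem~\ref{limits} the set of
limit points of $n_V(r)/r^3$ is $[0,c^*]$. Moreover $c^*>c_W$.
\end{corollary}

\begin{proof}
The first statement follows from lemma~\ref{upper}. Let $u$ attain the
maximum. The functions $\theta\lambda^{-3}u(\lambda z)$ with
$0\leq\theta\leq1$ and $\lambda>1$ lie in $\cU$. For all but countably many
$\lambda$ their Riesz measures do not charge the unit circle, and their masses
in the unit disc are then limit points of $n_V(r)/r^3$. These masses tend to
$\theta c^*$ as $\lambda\to1$.

For the last statement let $u:=\max(0,U-\lambda\Re z^{-1})$ in $\C_+$ and
$u:=0$ elsewhere, so that $u\in\cU$. If $\lambda>0$ is small and $\rho$ is
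close to $1$, then by (\ref{U}) its mean over $|z|=\rho$ is
$c_W\rho^3/3-\lambda/\pi\rho$. Its mass in the unit disc is therefore
$c_W+\lambda/\pi$.
\end{proof}

\underbar{Note} There is no conflict with the Weyl laws of \cite{DV,DN}.
Those hold outside a pluripolar subset of a finite-dimensional family of
potentials, whereas theorem~\ref{limits} refers to Baire category in $\cV$.

\begin{thebibliography}{99}
\bibitem{AAD} A.A. Abramov, A. Aslanyan and E.B. Davies, Bounds on complex
eigenvalues and resonances, J. Phys. A 34 (2001), 57--72.
\bibitem{AFV} C. Apostol, C. Foia\c s and D. Voiculescu, On the norm-closure
of nilpotents II, Rev. Roumaine Math. Pures Appl. 19 (1974).
\bibitem{Az} V. Azarin, \emph{Growth Theory of Subharmonic Functions},
Birkh\"auser, 2009.
\bibitem{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava,
Pseudospectral shattering, the sign function, and diagonalization in nearly
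matrix multiplication time, Found. Comput. Math. 23 (2023).
\bibitem{BG} Yu. Belov and P. Gubkin, Resonances sets of Schr\"odinger
operators, arXiv:2602.04828.
\bibitem{C1} T. Christiansen, Schr\"odinger operators with complex-valued
potentials and no resonances, Duke Math. J. 133 (2006).
\bibitem{C2} T.J. Christiansen, Schr\"odinger operators and the distribution
of resonances in sectors, Anal. PDE 5 (2012).
\bibitem{CH} T. Christiansen and P.D. Hislop, The resonance counting function
for Schr\"odinger operators with generic potentials, Math. Res. Lett. 12
(2005).
\bibitem{CS} E.U. Condon and G.H. Shortley, \emph{The Theory of Atomic
Spectra}, Cambridge Univ. Press, 1935, Chapter III.
\bibitem{Cu} T. Cunningham, Schr\"odinger operators with generic potentials
achieve maximal resonance density, arXiv:2606.09358.
\bibitem{Da} E.B. Davies, Approximate diagonalization, SIAM J. Matrix Anal.
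Appl. 29 (2007).
\bibitem{DN} T.-C. Dinh and V.-A. Nguyen, Distribution of scattering
resonances for generic Schr\"odinger operators, arXiv:1709.06375.
\bibitem{DV} T.-C. Dinh and D.-V. Vu, Asymptotic number of scattering
resonances for generic Schr\"odinger operators, Comm. Math. Phys. 326 (2014).
\bibitem{Dr} A. Drouot, Scattering resonances for highly oscillatory
potentials, arXiv:1509.04198.
\bibitem{DVW} V. Duch\^ene, I. Vuki\'cevi\'c and M.I. Weinstein, Scattering
and localization properties of highly oscillatory potentials,
arXiv:1201.3904.
\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of
Scattering Resonances}, Amer. Math. Soc., 2019.
\bibitem{Ed} A.R. Edmonds, \emph{Angular Momentum in Quantum Mechanics},
Princeton Univ. Press, 1957, Chapters 3 and 4.
\bibitem{H1} L. H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators I}, Springer, 1983.
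\bibitem{H2} L. H\"ormander, \emph{An Introduction to Complex Analysis in
Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{Ko} E. Korotyaev, Inverse resonance scattering on the half line,
Asymptot. Anal. 37 (2004).
\bibitem{MA} A.J. Mayo and A.C. Antoulas, A framework for the solution of the
generalized realization problem, Linear Algebra Appl. 425 (2007).
\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a
multidimensional Anderson tight binding model, Comm. Math. Phys. 177 (1996).
\bibitem{Ol} F.W.J. Olver, \emph{Asymptotics and Special Functions}, Academic
Press, 1974.
\bibitem{SB} A. S\'a Barreto, Remarks on the distribution of resonances in
odd dimensional Euclidean scattering, Asymptot. Anal. 27 (2001).
\bibitem{Sj} J. Sj\"ostrand, Weyl law for semi-classical resonances with
randomly perturbed potentials, arXiv:1111.3549.
\bibitem{St} P. Stefanov, Sharp upper bounds on the number of the scattering
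poles, J. Funct. Anal. 231 (2006).
\bibitem{Wo} W.M. Wonham, On pole assignment in multi-input controllable
linear systems, IEEE Trans. Automat. Control 12 (1967).
\bibitem{Z1} M. Zworski, Distribution of poles for scattering on the real
line, J. Funct. Anal. 73 (1987).
\bibitem{Z2} M. Zworski, Sharp polynomial bounds on the number of scattering
poles of radial potentials, J. Funct. Anal. 82 (1989).
\bibitem{Z3} M. Zworski, Sharp polynomial bounds on the number of scattering
poles, Duke Math. J. 59 (1989).
\bibitem{Z4} M. Zworski, Mathematical study of scattering resonances, Bull.
Math. Sci. 7 (2017).
\end{thebibliography}
\end{document}
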